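# False Discovery Control Beyond Root-n Sparsity: Statistical and Computational Limits under Unknown Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** In high dimensional regression with an unknown, unstructured design covariance, existing guarantees on the false discovery rate (FDR) require strong signals or a sparsity $s$ below $\sqrt n$. We determine what is possible in the whole range $s\log p=o(n)$. Let $\rho=s\log p/n$ be the minimax estimation rate. When $p$ is polynomially larger than $s^2$, the minimax squared error among estimators with FDR at most $q$ is of order $\rho+\rho^2\min(1/q,s)$. Beyond root-$n$ sparsity, every rate minimax estimator must therefore make false discoveries, yet the best one has FDR of order $\rho\to0$. We also give a selection rule that controls the FDR in finite samples for every design matrix. It finds signals at the Benjamini–Hochberg threshold once their number is much larger than $s^2\log p/n$, and below this number no rule has nontrivial worst-case power. The limits in polynomial time are different. A semidefinite program combines the minimax rate with vanishing FDR up to $s\approx n^{2/3}$. Under the bipartite planted clique conjecture this threshold is optimal, and we obtain the entire polynomial-time trade-off up to logarithmic factors.

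## 1. Introduction

Genetic association studies measure far more variables than subjects, and the variables are correlated in ways that the sample is too small to reveal. An investigator wants accurate effect estimates from such data, and also a list of discoveries of which few are false. We study these two aims in the linear model

$$y=X\beta+\varepsilon,\qquad \varepsilon\sim N(0,I_n).\tag{1.1}$$

Here $\beta\in\mathbb R^p$ has at most $s$ nonzero entries, $p\ge n$, and the rows of $X$ are independent $N(0,\Sigma)$ vectors, independent of $\varepsilon$. The matrix $\Sigma$ is well conditioned and otherwise unknown. Under polynomial sparsity the minimax squared error has order

$$\rho=\frac{s\log p}{n}.$$

The link between the two aims was established for normal means by Abramovich, Benjamini, Donoho and Johnstone [1], and was carried to independent Gaussian designs by Su and Candès [23]. Song and Cheng [22] made it a minimax question: how accurate can an estimator be if it may make only $d$ false discoveries on average? Their answer is $(s/n)\log(p/d)$. Under polynomial sparsity, eliminating false discoveries then costs only a constant factor. For $p>n$, their upper bound assumes $\Sigma=I$ and $s\log(p/s)=o(\sqrt n)$.

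Similar restrictions run through the literature on variable selection. Model-X knockoffs [10] need the design distribution. Screening and splitting methods [3, 11] need signals strong enough to survive screening, or else change the target of inference. The debiased Lasso [16, 24, 28] and the FDR procedure built on it [14] need $s$ below $\sqrt n$, unless $\Sigma^{-1}$ is known or sparse [15, 17]. For one coefficient the root-$n$ barrier is real: Cai and Guo [9] showed that an error of order $\rho$ is unavoidable when $\Sigma$ is unknown. To our knowledge, it has not been determined whether the barrier also applies to the FDR.

Our first objective is to answer the question of [22] for unknown $\Sigma$, at all sparsities with $\rho\to0$. Under the dimension conditions of Section 2, we prove

$$\inf_{\{\widehat\beta:\ \sup \mathrm{FDR}\le q\}}\ \sup_{\beta,\Sigma}\ \mathbb E\|\widehat\beta-\beta\|^2\ \asymp\ \rho+\rho^2\min\Big(\frac1q,\ s\Big).\tag{1.2}$$

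The same holds if the expected number of false discoveries is limited to $qs$. For polynomial-time estimators the corresponding rate, up to logarithmic factors, is

$$\rho+\rho\min\Big(\frac1q,\ \frac{s^{3/2}}{qn},\ \frac{s^2}{n}\Big).\tag{1.3}$$

The upper bound in (1.3) is unconditional, and the lower bound assumes the bipartite planted clique conjecture. For rate minimax estimators this gives three regimes, again up to logarithms.

1. ($s\ll n^{1/2}$) False discoveries can be eliminated, in polynomial time.
2. ($n^{1/2}\ll s\ll n^{2/3}$) About $s^2/n$ false discoveries are unavoidable. The best FDR is $s/n$, and the best polynomial-time FDR is $s^{3/2}/n$. Both tend to zero.
3. ($n^{2/3}\ll s\ll n$) The best FDR is still $s/n$, but the polynomial-time FDR is bounded away from zero.

The mechanism behind (1.2) is omitted-variable bias. Weak coefficients of total norm $\sqrt\rho$ cannot be located, and correlations of norm $\sqrt\rho$ with them cannot be detected. Together they produce a bias of size $\rho$. Coordinatewise debiasing allows for this bias at every coordinate. We show that joint debiasing makes $\rho$ a bound on the *Euclidean norm* of the bias over any $s$ coordinates. Only a few coordinates can then be badly biased, and the FDR tolerates a few errors.

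Our second objective is to describe power. Suppose that $k$ coefficients have size of order $\sqrt{\log p/n}$ and that the others are arbitrary. We show that they can be found under FDR control if $k\gg s^2\log p/n$, and cannot if $k\ll s^2\log p/n$. For $\sqrt n\ll s\ll n$, the table summarizes both objectives, with logarithms omitted.

| | $\Sigma$ known | $\Sigma$ unknown | $\Sigma$ unknown, polynomial time |
|---|---|---|---|
| Best FDR of a rate minimax estimator | at most $1/p$ | $s/n$ | $\min(1,s^{3/2}/n)$ |
| Number of signals needed for power | $1$ | $s^2/n$ | $s$ |

The proofs use several earlier ideas. Javanmard and Montanari [15] observed that the bias of the debiased Lasso is small at most coordinates when a good estimate of $\Sigma^{-1}$ is available. No such estimate exists here. Joint debiasing of a fixed group appears in [19, 25]. Our lower bounds develop the hidden-correlation construction of [9, 21], and our semidefinite certificate comes from sparse principal component analysis [5, 12]. The reduction uses rejection kernels, cloning and Hadamard rotations [7, 8, 18]. Recently, Xie and Huang [27] found computational barriers for the related problem of testing one linear functional of $\beta$.

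Section 2 states the trade-offs (1.2) and (1.3). Section 3 treats power and adaptation. Section 4 constructs the estimators, and Section 5 discusses what remains open. All proofs are in the Appendix.

**Notation.** The support of $b$ is $\xi(b)$, and $\widehat\xi=\xi(\widehat\beta)$. We put $\mathrm{FP}=|\widehat\xi\setminus\xi(\beta)|$, $\mathrm{FDP}=\mathrm{FP}/(|\widehat\xi|\vee1)$ and $\mathrm{FDR}=\mathbb E(\mathrm{FDP})$. Estimators may be randomized. The quantities $p,s,q,k$ may depend on $n$, and asymptotic bounds hold for all large $n$. We write $a\prec b$ if $a/b\to0$, and $a\asymp b$ if $a/b$ is bounded away from $0$ and $\infty$. Constants $c,C>0$ depend only on fixed parameters. The largest absolute entry of a matrix is $\|\cdot\|_{\max}$.

## 2. Estimation Rate and False Discovery Control under Unknown Design

Fix $M>1$ and $\delta\in(0,1)$, and let

$$\Theta=\{(\beta,\Sigma):\ \|\beta\|_0\le s,\ \|\beta\|_\infty\le p,\ M^{-1}I\preceq\Sigma\preceq MI\}.$$

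The bound on $\|\beta\|_\infty$ serves only to turn high-probability bounds into bounds in expectation. Write $R(\widehat\beta)=\sup_\Theta\mathbb E\|\widehat\beta-\beta\|^2$. We use three conditions.

- **C1:** $n\le p$, $s\le p^{1-\delta}$ and $\rho\to0$.
- **C2:** $s^2\le p^{1-\delta}$.
- **C3:** $s\ge\sqrt n$ and $\log p=O(\log n)$.

Condition C2 is the one used in [9]. It enters only the lower bounds.

Let $\mathcal D(q)$ be the class of estimators that satisfy at least one of

$$\sup_\Theta\mathrm{FDR}\le q,\qquad\qquad\sup_\Theta\mathbb E(\mathrm{FP})\le qs.\tag{2.1}$$

As in [22], $\Omega_o(c_1)=\{\widehat\beta:R(\widehat\beta)\le c_1\rho\}$ denotes a class of rate minimax estimators.

### 2.1 Unrestricted Estimators

We begin with the lower bound.

**Theorem 2.1.** *Assume C1, $0<q\le1$ and $s^2\le(1+qs)p^{1-\delta}$. Every $\widehat\beta\in\mathcal D(q)$ satisfies*

$$R(\widehat\beta)\ge c\{\rho+\rho^2\min(1/q,s)\}.$$

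The estimator of Section 4.1 matches it.

**Theorem 2.2.** *Assume C1 and $1/p\le q\le1$. There is an estimator that satisfies both constraints in (2.1) and*

$$R(\widehat\beta)\le C\{\rho+\rho^2\min(1/q,s)\}.$$

Under C1 and C2, these theorems prove (1.2) for all $q\in[1/p,1]$. Solving for $q$ gives the false discovery behavior of rate minimax estimators.

**Corollary 2.1.** *Assume C1 and let $c_1$ be a sufficiently large constant.*

*(a) If $s^2\log p\le n$, some $\widehat\beta\in\Omega_o(c_1)$ has $\mathrm{FDR}\le1/p$ and $\mathbb E(\mathrm{FP})\le s/p$ on $\Theta$.*

*(b) If $s^2\log p\succ n$ and $n\le p^{1-\delta}$, then*

$$\inf_{\Omega_o(c_1)}\sup_\Theta\mathrm{FDR}\asymp\frac{s\log p}{n},\qquad \inf_{\Omega_o(c_1)}\sup_\Theta\mathbb E(\mathrm{FP})\asymp\frac{s^2\log p}{n}.$$

**Remark 1.** In [22], the constant $c_1$ determines the exponent of the FDR. In part (b) it has no effect on the order. The covariances used in the lower bound satisfy $\|\Sigma-I\|_{\rm op}=O(\sqrt\rho)$, so a vanishing uncertainty about the design already causes this change.

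**Remark 2.** If $\Sigma$ is known, one can fit the Lasso on half of the sample and debias it with $\Sigma^{-1}$ on the other half [9, 17]. Each coordinate of the error is then conditionally an average of independent centered sub-exponential variables. Thresholding at $C\sqrt{\log p/n}$ gives risk $O(\rho)$ and $\mathrm{FDR}\le1/p$. The second term of (1.2) is thus entirely the cost of not knowing $\Sigma$.

### 2.2 Polynomial-Time Estimators

As is customary in average-case reductions, we allow real arithmetic and Gaussian sampling at unit cost. Our computational lower bounds assume the bipartite planted clique conjecture of Brennan and Bresler [7], in the following form.

**Hypothesis BPC.** *Let $N,N'\to\infty$ with $\log N\asymp\log N'$, $m\prec\sqrt N$ and $m'\prec\sqrt{N'}$. Under the null, one observes an $N\times N'$ matrix of independent fair bits. Under the alternative, the entries of a uniformly random $m\times m'$ submatrix are first set to one. No sequence of randomized polynomial-time tests has total error probability tending to zero.*

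**Theorem 2.3.** *Assume C1–C3, BPC and $0<q\le1$. Every polynomial-time $\widehat\beta\in\mathcal D(q)$ satisfies*

$$R(\widehat\beta)\ge c\rho\Big\{1+\min\Big(\frac1q,\ \frac{s^{3/2}}{qn\log^4p},\ \frac{s^2}{n\log^4p}\Big)\Big\}.$$

**Theorem 2.4.** *Assume C1, $s\ge\log p$ and $1/p\le q\le1$. There is a polynomial-time estimator that satisfies both constraints in (2.1) and*

$$R(\widehat\beta)\le C\rho\Big\{1+\min\Big(\frac1q,\ \frac{s^{3/2}\sqrt{\log p}}{qn},\ \frac{s^2\log p}{n}\Big)\Big\}.$$

**Corollary 2.2.** *Assume C1–C3 and let $c_1$ be a sufficiently large constant. Some polynomial-time $\widehat\beta\in\Omega_o(c_1)$ has $\sup_\Theta\mathrm{FDR}\le s^{3/2}\sqrt{\log p}/n$. If BPC holds and $s\succ\sqrt n\log^2p$, every polynomial-time $\widehat\beta\in\Omega_o(c_1)$ has*

$$\sup_\Theta\mathrm{FDR}\ge c\min\Big(1,\ \frac{s^{3/2}}{n\log^4p}\Big).$$

Thus rate minimaxity, vanishing FDR and polynomial time are compatible when $s\prec n^{2/3}/\log^{1/3}p$. Under BPC they are incompatible when $s\ge n^{2/3}\log^3p$.

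## 3. Power and Adaptation

We now ask which signals can be discovered under FDR control. Put $\omega(\Sigma)=\max_j(\Sigma^{-1})_{jj}$. For $1\le k\le s$ and $\tau>1$, define

$$\mathrm{Pow}_{k,\tau}(\widehat\beta)=\inf\ \mathbb E\,\frac{|\widehat\xi\cap K|}{k}.$$

The infimum is over all $(\beta,\Sigma)\in\Theta$ and all sets $K$ of size $k$ with

$$\min_{j\in K}|\beta_j|\ge\tau\sqrt{\frac{2\,\omega(\Sigma)\log(p/k)}{n}}.$$

No condition is placed on the size of the other coefficients. At $\tau=1$ the right side is the threshold of the Benjamini–Hochberg procedure for normal means with variance $\omega(\Sigma)/n$ [2]. Power $q$ is trivial, since one may select everything with probability $q$.

**Theorem 3.1.** *Assume C1, and fix $q\in(0,1)$ and $\tau>1$.*

*(a) If C2 holds and $k\prec s^2\log p/n$, every estimator with $\sup_\Theta\mathrm{FDR}\le q$ has $\mathrm{Pow}_{k,\tau}\le q+o(1)$.*

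*(b) If $k\succ s^2\log p/n$, the step-up estimator of Section 4.1, with a sufficiently small constant $\eta$, has $\sup_\Theta\mathrm{FDR}\le q$ and $\mathrm{Pow}_{k,\tau}\to1$. It does not use $k$.*

Since $s^2\log p/n=s\rho\prec s$, it is enough that a vanishing fraction of the signals reach the threshold. The root-$n$ barrier is therefore not a statistical obstacle to FDR control. The next theorem shows that it is a computational one.

**Theorem 3.2.** *Assume C1–C3 and BPC, and fix $q\in(0,1)$ and $\tau>1$. If $s\ge\sqrt n\log^4p$ and $k\prec s$, every polynomial-time estimator with $\sup_\Theta\mathrm{FDR}\le q$ has $\mathrm{Pow}_{k,\tau}\le q+o(1)$.*

**Remark 3.** The condition $k\prec s$ is needed. For any $\epsilon>0$, the Lasso thresholded at a large multiple of $\sqrt{\log p/n}$ has, with high probability, at most $\epsilon s$ false discoveries. It also misses at most $\epsilon s$ of the signals that exceed twice the threshold. If $k\asymp s$ and $\tau$ is large, one can report its support whenever that support has at least $k/2$ elements.

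Our estimators take the sparsity bound $s$ as an input. The estimator of [22] adapts to $s$, under the condition $s\log(p/s)\prec\sqrt n$. With unknown design, that condition is necessary up to the logarithm.

**Theorem 3.3.** *Assume C1, C2 and $s\succ\sqrt n$. Suppose that, when $\Sigma=I$, $\|\widehat\beta-\beta\|^2=O_P(\log p/n)$ uniformly over $1$-sparse $\beta$ with $\|\beta\|\le1$. Then $\sup_\Theta\mathrm{FDR}(\widehat\beta)\to1$.*

## 4. Optimal Debiased Estimators

### 4.1 Joint Debiasing

Let $\widetilde\beta$ be a least squares estimator over $s$-sparse vectors. For a matrix $W\in\mathbb R^{n\times p}$ with columns $w_j$, put

$$b=\widetilde\beta+W^T(y-X\widetilde\beta)=\beta+g+\Delta,\qquad g=W^T\varepsilon,\quad\Delta=(I-W^TX)(\widetilde\beta-\beta).\tag{4.1}$$

The noise $g$ and the bias $\Delta$ are governed by

$$v(W)=\max_j\|w_j\|,\qquad\zeta(W)=\max_{|T|\le s}\ \sup_{0<\|h\|_0\le2s}\frac{\|\{(I-W^TX)h\}_T\|}{\|Xh\|}.$$

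If some $2s$ columns of $X$ are linearly dependent, the estimators of this subsection are set to zero. Otherwise, fix $\eta\in(0,1]$ and let $W$ minimize the convex function $v(W)+\eta\zeta(W)/\sqrt\rho$, breaking ties by Frobenius norm. Put

$$v=v(W),\qquad B=10\,\zeta(W)\sqrt{s\log p}.$$

These quantities depend on the data only through $X$. Computing $\widetilde\beta$ and $\zeta$ requires a search over subsets.

**Lemma 4.1.** *(a) Let $p\ge\max(3,2s)$. For every fixed $X$ as above and every $s$-sparse $\beta$, with probability at least $1-p^{-4}$,*

$$\|\Delta_T\|\le B\quad\text{for all }|T|\le s.\tag{4.2}$$

*(b) Under C1, uniformly on $\Theta$ and with probability $1-O(p^{-4})$,*

$$\sqrt n\,v\le\sqrt{\omega(\Sigma)}+C\eta+o(1),\qquad B\le C\rho/\eta.$$

The next lemma converts a bound on the total size of the false coefficients into false discovery control.

**Lemma 4.2.** *Given $\bar\beta\in\mathbb R^p$, $B\ge0$ and $q\in(0,1]$, there is a randomized polynomial-time rule that sets some entries of $\bar\beta$ to zero and has the following property. For every $s$-sparse $\beta$ with $\|\bar\beta_{\xi(\beta)^c}\|\le B$, its output $\widehat\beta$ satisfies*

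$$\mathrm{FP}\le qs,\qquad\mathbb E(\mathrm{FDP})\le q,\qquad\|\widehat\beta-\bar\beta\|^2\le6B^2\min(1/q,s).$$

*The expectation is over the randomization.*

We use two estimators.

The **truncated estimator** takes $\eta=1$ and soft-thresholds $b$ at $\lambda=4v\sqrt{\log p}+B/\sqrt s$, giving $\bar\beta$. It then applies Lemma 4.2 at level $q/2$ and clips the entries to $[-p,p]$.

The **step-up estimator** adds an allowance for bias to the Benjamini–Yekutieli procedure [4]. Let $H_p=\sum_{i\le p}1/i$, and for $1\le i\le p$ define

$$\mathbb P\{|N(0,1)|>z_i\}=\frac{qi}{3pH_p},\qquad m_i=\min(\lfloor qi/3\rfloor+1,\ s),\qquad\lambda_i=vz_i+\frac{B}{\sqrt{m_i}}.$$

Let $\widehat k$ be the largest $i$ such that at least $i$ of the $|b_j|$ exceed $\lambda_i$. The estimator is $\widehat\beta_j=b_j1\{|b_j|>\lambda_{\widehat k}\}$, or zero if there is no such $i$.

**Theorem 4.1.** *Let $p\ge\max(3,2s)$ and $1/p\le q\le1$. For every fixed design matrix and every $s$-sparse $\beta$, both estimators have $\mathrm{FDR}\le q$. The truncated estimator also has $\mathbb E(\mathrm{FP})\le qs$.*

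The design distribution is needed only for accuracy and power.

### 4.2 Semidefinite Debiasing

Fit the Lasso on the first half of the sample, and let $J$ index its $s$ largest entries in absolute value. In this subsection $(X,y)$ denotes the second half, and $Z=X_{J^c}$. For a large constant $C_0$, find a matrix $W$ with $s$ columns and a symmetric matrix $\Gamma$ such that

$$W^TX_J=I,\quad W^TW\preceq\frac{C_0}{n}I,\quad Z^TWW^TZ\preceq\frac{C_0}{n}(sI+\Gamma),\quad\|\Gamma\|_{\max}\le\sqrt{s\log p}.\tag{4.3}$$

By Schur complements, this is a semidefinite feasibility problem. Let $\bar\beta$ vanish outside $J$, and on $J$ let it be $W^Ty$ soft-thresholded at $4\sqrt{C_0\log p/n}$. Then apply Lemma 4.2 at level $q/2$, with

$$B^2=C\rho\,\frac{s^{3/2}\sqrt{\log p}}{n}.\tag{4.4}$$

This gives the middle term in Theorem 2.4. The other two terms come from the Lasso and from coordinatewise debiasing.

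## 5. Conclusion and Discussion

With unknown design, the logarithmic trade-off of [22] gives way to a polynomial one beyond root-$n$ sparsity. Eliminating false discoveries becomes incompatible with the minimax rate. Making the FDR vanish remains compatible with it whenever consistent estimation is possible. Under BPC, polynomial time reduces this range to $s\approx n^{2/3}$.

Several questions remain. The two computational bounds differ by logarithmic factors. Theorem 2.1 does not cover very small $q$ when $s^2>p^{1-\delta}$, and we have not treated near-linear sparsity. We also do not claim that the constant $\omega(\Sigma)$ in Section 3 is optimal for each $\Sigma$. Finally, the noise variance is known, as in [22]. Estimating it without losing the finite-sample guarantee of Theorem 4.1 would be useful in practice.

## Appendix A. Proofs

We use two standard facts, both valid under C1.

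**(F1)** With a penalty level $C\sqrt{\log p/n}$, the Lasso has squared error $O(\rho)$ with probability $1-O(p^{-4})$, uniformly on $\Theta$ [6, 20].

**(F2)** Every estimator has $R(\widehat\beta)\ge c\rho$ [26]. This follows from Fano's inequality with $\Sigma=I$ and nonzero entries of order $\sqrt{\log p/n}$.

An estimator clipped to $[-p,p]$ has loss at most $4p^3$. Events of probability $O(p^{-4})$ therefore add $O(1/p)=O(\rho)$ to its risk, $O(p^{-4})$ to its FDR and $O(p^{-3})$ to $\mathbb E(\mathrm{FP})$. Clipping preserves the support and does not increase the loss on $\Theta$.

### A.1 Upper bounds

**Proof of Lemma 4.1.** (a) The vector $h=\widetilde\beta-\beta$ is $2s$-sparse and satisfies $\|Xh\|^2\le2\varepsilon^TXh$. Hence $\|Xh\|\le2\max_{|T|=2s}\|P_T\varepsilon\|$, where $P_T$ projects onto the columns of $X_T$. By Gaussian concentration, each $\|P_T\varepsilon\|$ exceeds $\sqrt{2s}+\sqrt{12s\log p}$ with probability at most $p^{-6s}$. There are at most $p^{2s}$ sets $T$. So $\|Xh\|\le10\sqrt{s\log p}$ with probability at least $1-p^{-4}$, and (4.2) follows from the definition of $\zeta$.

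(b) We compare $W$ with $W^*=X\Sigma^{-1}/n$. Let $x_i$ be the rows of $X$. For unit vectors $a$ and $h$,

$$a^T(W^{*T}X-I)h=\frac1n\sum_{i=1}^n\{(a^T\Sigma^{-1}x_i)(x_i^Th)-a^Th\}.\tag{A.1}$$

The summands are centered products of Gaussian variables with variances at most $M$. By Bernstein's inequality, (A.1) exceeds $x\le1$ in absolute value with probability at most $2e^{-cnx^2}$.

Take $1/4$-nets of the unit spheres on all supports of sizes $s$ and $2s$. They give at most $(9p)^{3s}$ pairs. With probability $1-O(p^{-4})$, (A.1) is therefore at most $C\sqrt\rho$ for all $s$-sparse $a$ and $2s$-sparse $h$. The same argument gives $\|Xh\|^2\ge n/(2M)$ for all such $h$. Thus $\zeta(W^*)\le C\sqrt{\rho/n}$.

Also, $n^2\|w_j^*\|^2$ has the law of $(\Sigma^{-1})_{jj}\chi_n^2$. So $\sqrt n\,v(W^*)\le\sqrt{\omega(\Sigma)}+o(1)$ with probability $1-O(p^{-4})$. By the choice of $W$,

$$\sqrt n\,\{v(W)+\eta\zeta(W)/\sqrt\rho\}\le\sqrt{\omega(\Sigma)}+C\eta+o(1).$$

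Both claims follow. ∎

**Proof of Lemma 4.2.** If $B=0$, return $\bar\beta$. Otherwise, first delete the entries with $\bar\beta_j^2\le B^2/(qs\vee1)$. Fewer than $qs\vee1$ false entries remain. The deleted entries have squared norm at most

$$\frac{sB^2}{qs\vee1}+B^2\le2B^2\min(1/q,s).$$

If $qs\le1$, no false entry remains and we stop.

If $qs>1$, divide the remaining entries into groups $G_i=\{j:2^i\le\bar\beta_j^2<2^{i+1}\}$, $i\in\mathbb Z$. Draw $\Lambda$ uniformly from $(0,4B^2/q)$, and delete every group $G_i$ with $\sum_{l\le i}\|\bar\beta_{G_l}\|^2\le\Lambda$. This removes squared norm at most $4B^2/q$.

A nonempty group $G_i$ is the lowest retained group with probability at most

$$\frac{q\|\bar\beta_{G_i}\|^2}{4B^2}\le\frac{q|G_i|2^{i+1}}{4B^2}.$$

On that event, $|\widehat\xi|\ge|G_i|$. Hence, for $j\in G_l$,

$$\mathbb E\,\frac{1\{j\in\widehat\xi\}}{|\widehat\xi|\vee1}\le\sum_{i\le l}\frac{q\,2^{i+1}}{4B^2}\le\frac{q\bar\beta_j^2}{B^2}.$$

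Summing over $j\notin\xi(\beta)$ gives $\mathbb E(\mathrm{FDP})\le q$. ∎

**Proof of Theorem 4.1.** On the event (4.2), for every $1\le m\le s$,

$$\#\{j:|\Delta_j|>B/\sqrt m\}<m.\tag{A.2}$$

Consider the truncated estimator. With probability at least $1-2p^{-4}$, both (4.2) and $\|g\|_\infty\le4v\sqrt{\log p}$ hold. Then $|\bar\beta_j|\le(|\Delta_j|-B/\sqrt s)_+$ whenever $\beta_j=0$. By (A.2) and (4.2), $\|\bar\beta_{\xi(\beta)^c}\|\le B$. Lemma 4.2 gives

$$\mathrm{FDR}\le q/2+2p^{-4}\le q,\qquad\mathbb E(\mathrm{FP})\le qs/2+2p^{-3}\le qs.$$

For the step-up estimator, let $i_j=\min\{i:|g_j|>vz_i\}$, with $\min\emptyset=\infty$. Since $\mathbb P(i_j\le i)\le qi/(3pH_p)$, summation by parts gives $\mathbb E(1/i_j)\le q/(3p)$.

A false discovery $j$ has either $i_j\le\widehat k$ or $|\Delta_j|>B/\sqrt{m_{\widehat k}}$. By (A.2), at most $q\widehat k/3$ are of the second kind. As $|\widehat\xi|\ge\widehat k$, on the event (4.2) we have $\mathrm{FDP}\le q/3+\sum_j1/i_j$. Therefore $\mathrm{FDR}\le2q/3+p^{-4}\le q$. ∎

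**Proof of Theorem 2.2.** The truncated estimator satisfies (2.1) by Theorem 4.1. Work on the event used in that proof and on the event of Lemma 4.1(b). For $j\in\xi(\beta)$ we have $|\bar\beta_j-\beta_j|\le2\lambda+|\Delta_j|$. Hence

$$\|\bar\beta-\beta\|\le2\lambda\sqrt s+2B\le C\sqrt\rho.$$

Since $B\le C\rho$, Lemma 4.2 changes $\bar\beta$ by a vector of squared norm at most $C\rho^2\min(1/q,s)$. ∎

**Proof of Theorem 3.1(b).** FDR control is given by Theorem 4.1. Put

$$\mu=\sqrt{2\omega(\Sigma)\log(p/k)/n},\qquad\epsilon=(\tau-1)/3,\qquad k'=\lceil k/2\rceil.$$

By C1, $\mu^2\asymp\log p/n$ and $z_{k'}\le(1+o(1))\sqrt{2\log(p/k)}$. On the events of Lemma 4.1,

$$\frac{B^2}{\mu^2}\le\frac{Cs^2\log p}{\eta^2n}\prec k.$$

Since $m_{k'}\ge qk/6$, a small enough constant $\eta$ ensures that $\lambda_{k'}<(1+\epsilon)\mu$.

At most $B^2/(\epsilon\mu)^2=o(k)$ indices in $K$ have $|\Delta_j|>\epsilon\mu$. By Markov's inequality, $o_P(k)$ of them have $|g_j|>\epsilon\mu$. All other indices in $K$ have $|b_j|>\lambda_{k'}$. With probability tending to one there are at least $k'$ of these. Then $\widehat k\ge k'$, and all of them are selected because $\lambda_i$ is nonincreasing. These bounds are uniform in $(\beta,\Sigma,K)$. ∎

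**Proof of Theorem 2.4.** Let $\beta^0$ be the first-half Lasso restricted to $J$. It is a best $s$-sparse approximation to the Lasso, so its error is at most twice as large in norm. By (F1), outside an event of probability $O(p^{-4})$,

$$\|\beta_{J^c}\|^2\le\|\beta^0-\beta\|^2\le C\rho.\tag{A.3}$$

We give one estimator for each term of the minimum. Each is clipped to $[-p,p]$, and is set to zero if its program is infeasible.

*First term.* Apply Lemma 4.2 to $\beta^0$, at level $q/2$ and with $B^2=C\rho$. The risk is at most $C\rho/q$.

*Third term.* As in [16], find $W$ with $v(W)\le C/\sqrt n$ and $\|I-W^TX\|_{\max}\le C\sqrt{\log p/n}$. By (A.1), $W^*$ is feasible for this convex program with probability $1-O(p^{-4})$. Use (4.1) with $\beta^0$ in place of $\widetilde\beta$. Since $\|\beta^0-\beta\|_1\le C\sqrt{s\rho}$, with the same probability

$$\|b-\beta\|_\infty\le C(\sqrt{\log p/n}+\rho).$$

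Thresholding at this level gives no false discovery and a loss of at most $C(\rho+s\rho^2)$.

*Second term.* Condition on the first half, and let $n'$ be the size of the second. We show that (4.3) is feasible. Put $\Psi=\Sigma^{-1}$ and

$$V=X\Psi_{\cdot J}(\Psi_{JJ})^{-1/2}.$$

The entries of $V$ are independent standard normals. They are independent of $Z$, because $(\Psi\Sigma)_{JJ^c}=0$. Moreover, $\mathbb E(V^TX_J/n')=(\Psi_{JJ})^{-1/2}$, whose singular values are at least $M^{-1/2}$. The net argument used for (A.1) shows that, with probability $1-O(p^{-4})$,

$$\|(V^TX_J)^{-1}\|_{\rm op}\le C/n,\qquad\|V\|_{\rm op}^2\le Cn.$$

Take $W=V(X_J^TV)^{-1}$. Then $W^TX_J=I$ and $WW^T\preceq(C/n)\Pi$, where $\Pi$ projects onto the columns of $V$.

As $\Pi$ is independent of $Z$, the matrix $Z^T\Pi Z$ is Wishart with $s$ degrees of freedom and scale $\Sigma_{J^cJ^c}\preceq MI$. Since $s\ge\log p$, Bernstein's inequality gives

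$$\|Z^T\Pi Z-s\Sigma_{J^cJ^c}\|_{\max}\le C\sqrt{s\log p}$$

with probability $1-O(p^{-4})$. So (4.3) is feasible for large $C_0$. Enlarging $C_0$ leaves constant-factor slack in all the inequalities, so a solution can be found in polynomial time.

For any solution,

$$W^Ty=\beta_J+W^TZ\beta_{J^c}+W^T\varepsilon.$$

Since $\beta_{J^c}$ is $s$-sparse, (4.3) and (A.3) give

$$\|W^TZ\beta_{J^c}\|^2\le\frac{C_0}{n}\big(s\|\beta_{J^c}\|^2+\sqrt{s\log p}\,\|\beta_{J^c}\|_1^2\big)\le B^2,$$

with $B$ as in (4.4). The soft threshold exceeds $\|W^T\varepsilon\|_\infty$ with probability at least $1-p^{-4}$. Then $\|\bar\beta_{\xi(\beta)^c}\|\le B$ and $\|\bar\beta-\beta\|^2\le C(\rho+B^2)$. Lemma 4.2 gives (2.1) and a risk of at most $C(\rho+B^2/q)$. ∎

### A.2 Statistical lower bounds

We have $\mathrm{FDP}\ge\mathrm{FP}/(\mathrm{FP}+s)\ge\min(\mathrm{FP},s)/(2s)$. Hence every $\widehat\beta\in\mathcal D(q)$ satisfies

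$$\sup_\Theta\mathbb E\min(\mathrm{FP},s)\le2qs.\tag{A.4}$$

All lower bounds use the following construction. Let $s'=\lfloor s/2\rfloor$. Fix a set $J$, a set $U\subset J^c$ of size $s'$, vectors $a,\gamma\in\mathbb R^J$ and a number $\nu>0$. Put $u=\mathbf 1_U/\sqrt{s'}$ and $\nu'=\nu/\sqrt{1+\nu^2}$. From independent standard Gaussian $x_J\in\mathbb R^J$, $e\in\mathbb R$ and $z\in\mathbb R^{J^c}$, form one observation by

$$x_{J^c}=z+(a^Tx_J+\nu e)u,\qquad y=\gamma^Tx_J+\sqrt{1+\nu^2}\,e.\tag{A.5}$$

**Lemma A.1.** *Independent copies of (A.5) follow model (1.1) with*

$$\beta_J=\gamma-\nu'a,\qquad\beta_{J^c}=\nu'u.$$

*If $\kappa^2=\|a\|^2+\nu^2<1$, the eigenvalues of $\Sigma$ lie in $[(1-\kappa)^2,(1+\kappa)^2]$.*

*Proof.* Substitution gives $y-x^T\beta=(e-\nu u^Tz)/\sqrt{1+\nu^2}$. This is standard normal and uncorrelated with $x$. The linear map from $(x_J,z,e)$ to $x$ differs from the projection onto $(x_J,z)$ by a map of norm $\kappa$, which gives the eigenvalue bounds. ∎

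Let $\bar P$ be the law of the $n$ observations when $U$ is uniformly random. Let $Q$ be their law when the first equation in (A.5) is replaced by $x_{J^c}=z$. The law $Q$ does not depend on $a$. Put

$$\nu_0^2=\frac{\delta s'\log p}{8n},\qquad\epsilon_n=s^2p^{\delta/2-1}.$$

**Lemma A.2.** *Assume C1, $|J|\le s/2$ and $\kappa^2\le2\nu_0^2$. Then $\mathrm{KL}(\bar P\|Q)\le\epsilon_n$. Under the joint law of $U$ and the data, every estimator satisfies*

$$\mathbb E\,\frac{|\widehat\xi\cap U|}{|\widehat\xi|\vee1}\le(\epsilon_ne^{\epsilon_n})^{1/2}.$$

*Proof.* Let $L_U$ be the likelihood ratio with respect to $Q$, and let $p'=|J^c|\ge p/2$. The variable $a^Tx_J+\nu e$ is $N(0,\kappa^2)$. Integrating first over $x_{J^c}$, and using $\kappa\to0$, we get

$$\mathbb E_Q(L_UL_{U'})=\Big(1-\frac{2\kappa^2|U\cap U'|}{s'}\Big)^{-n/2}\le\exp\Big(\frac{2n\kappa^2|U\cap U'|}{s'}\Big)\le p^{\delta|U\cap U'|/2}.$$

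For independent $U$ and $U'$, the overlap is hypergeometric. Its moment generating function is at most the corresponding binomial one [13]. Therefore

$$1+\chi^2(\bar P\|Q)\le(1+s'p^{\delta/2}/p')^{s'}\le e^{\epsilon_n},$$

which gives the first claim.

Put $L^{(j)}=\mathbb E(L_U\mid j\in U)$, the average being over $U$ only. The same calculation gives $\mathbb E_Q(L^{(j)})^2\le p^{\delta/2}e^{\epsilon_n}$. The weights $1\{j\in\widehat\xi\}/(|\widehat\xi|\vee1)$ have sum of squares at most one. By the Cauchy–Schwarz inequality, the expectation in the second claim is

$$\frac{s'}{p'}\sum_{j\in J^c}\mathbb E_Q\Big(\frac{1\{j\in\widehat\xi\}}{|\widehat\xi|\vee1}L^{(j)}\Big)\le\frac{s'}{p'}\big(p'p^{\delta/2}e^{\epsilon_n}\big)^{1/2}\le(\epsilon_ne^{\epsilon_n})^{1/2}.\qquad∎$$

**Proof of Theorem 2.1.** By (F2), it suffices to prove $R(\widehat\beta)\ge cs\rho^2/(1+qs)$. Put $m=\lceil256(1+qs)\rceil$. If $m>s'/2$, this also follows from (F2). So assume $m\le s'/2$.

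Take $|J|=s'$, and let $D$ be a uniformly random subset of $J$ of size $m$. In (A.5), set

$$\nu=\nu_0,\qquad a=\frac{\nu_0}{\sqrt m}\mathbf 1_D,\qquad t=\frac{\nu'\nu_0}{\sqrt m},\qquad\gamma=t\mathbf 1.$$

By Lemma A.1, $(\beta,\Sigma)\in\Theta$, and $\beta_j$ equals $0$ on $D$ and $t$ on $J\setminus D$. Let $P$ be the joint law of $D$ and the data. Let $Q'$ be the law under which the data follow $Q$ independently of $D$. By Lemma A.2, $\mathrm{KL}(P\|Q')\le\epsilon_n\le1+qs$.

Suppose that $R(\widehat\beta)\le s't^2/8$. By Markov's inequality, with $P$-probability at least $1/2$, at most $s'/4$ indices of $J\setminus D$ are missed. In that case $|\widehat\xi\cap J|\ge s'/4$. Define

$$\mathcal E=\{|\widehat\xi\cap J|\ge s'/4,\ |\widehat\xi\cap D|\le m/8\}.$$

Hoeffding's inequality for sampling without replacement gives $Q'(\mathcal E)\le e^{-m/32}$. By the data processing inequality,

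$$P(\mathcal E)\le\frac{\mathrm{KL}(P\|Q')+\log2}{m/32}\le\frac14.$$

Hence $P(\mathrm{FP}>m/8)\ge1/4$. It follows that $\mathbb E\min(\mathrm{FP},s)\ge m/32>2qs$, which contradicts (A.4). Thus

$$R(\widehat\beta)>s't^2/8\ge cs\rho^2/(1+qs).\qquad∎$$

**Proof of Corollary 2.1.** For (a), take $q=1/p$ in Theorem 2.2. For the upper bounds in (b), take $q=\rho$. For the lower bounds, take $q=c'\rho$ with a small constant $c'$. Then $qs\to\infty$, and $s^2\le qs\,p^{1-\delta}$ because $n\le p^{1-\delta}$. By Theorem 2.1, every member of $\mathcal D(q)$ has risk at least $c\rho/c'>c_1\rho$. ∎

**Proof of Theorem 3.1(a).** Choose $m$ with $k\prec m\prec s\rho$. Take $|J|=k+m$, and let $D\subset J$ be uniformly random of size $m$. Set

$$t=\tau\sqrt{2M\log p/n},\qquad\nu=\nu_0,\qquad a=(t/\nu')\mathbf 1_D,\qquad\gamma=t\mathbf 1.$$

Then $\|a\|^2\asymp m/s\prec\rho$, so Lemmas A.1 and A.2 apply. The set $K=J\setminus D$ is admissible in the definition of power, and $\xi(\beta)=K\cup U$.

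By C2, $\epsilon_n\to0$. By Pinsker's inequality, the joint law of $D$ and the data is within $o(1)$ in total variation of a product law. Together with Lemma A.2, this gives

$$\mathbb E\,\frac{|\widehat\xi\cap(K\cup U)|}{|\widehat\xi|\vee1}\le\frac{k}{k+m}+o(1)=o(1).$$

Hence $q\ge\mathbb E(\mathrm{FDP})\ge\mathbb P(\widehat\xi\ne\emptyset)-o(1)$. The probability on the right is at least $\mathrm{Pow}_{k,\tau}$. ∎

**Proof of Theorem 3.3.** Take $J=\{1\}$, $a=\nu_0$, $\nu^2=(s\sqrt n)^{-1/2}$ and $\gamma=\nu'a$. Since $s\succ\sqrt n$,

$$\nu\le\nu_0,\qquad\sqrt n\,\nu^2\to0,\qquad\gamma^2\succ\log p/n.$$

Under $Q$, the data follow a linear model with $\Sigma=I$, a single nonzero coefficient $\gamma$, and noise variance $1+\nu^2$. Changing this variance to one changes the law by $O(\sqrt n\,\nu^2)$ in total variation. The assumption on $\widehat\beta$ therefore gives $Q(\widehat\xi\ne\emptyset)\to1$.

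By Lemma A.2 and C2, $\bar P(\widehat\xi\ne\emptyset)\to1$ as well. In the models that make up $\bar P$, the true support is $U$. The second part of Lemma A.2 now gives $\mathbb E(\mathrm{FDP})\to1$. ∎

### A.3 Computational lower bounds

The first lemma is a form of the rejection kernel of [8, 18].

**Lemma A.3.** *Let $f_\theta$ be the $N(\theta,I)$ density and let $0<\pi\le1/2$. Suppose that*

$$\|\theta\|^2/2+\|\theta\|\sqrt{8\log p}\le\log(1/\pi).$$

*Let $f^\dagger$ be the density proportional to $(f_0-\pi f_\theta)_+$. Then $\pi f_\theta+(1-\pi)f^\dagger$ is within $p^{-4}$ of $f_0$ in total variation.*

*Proof.* The integral of $(f_0-\pi f_\theta)_+$ is at least $1-\pi$, so the mixture is at most $\max(f_0,\pi f_\theta)$. The distance is therefore at most

$$\int(\pi f_\theta-f_0)_+\le\mathbb P\{N(0,1)>\sqrt{8\log p}\}\le p^{-4}.\qquad∎$$

The density $f^\dagger$ can be sampled by rejection from $f_0$, with acceptance probability at least $1/2$. Stopping after $C\log p$ trials adds a negligible error.

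The next lemma says that no efficient procedure can locate the coordinates affected by the hidden bias.

**Lemma A.4.** *Assume C1–C3 and BPC. Let $N$ and $d$ be powers of two with $s/4\le N\le n/2$ and $3\log_2p\le d\le N$. Let $J=\{1,\dots,N\}$ and $\gamma_0\in\{0,1\}$. There are a number $t>0$ and a random triple $(w,\beta,\Sigma)$ with the following properties.*

*(i)* $\displaystyle t^2\ge c\rho\min\Big(\frac1d,\ \frac{s\sqrt N}{dn\log^4p},\ \frac{s}{n\log^4p}\Big).$

*(ii) $w\in\mathbb Z^N$, $\|w\|^2=d$ and $\beta_J=t(\gamma_0\mathbf 1-w)$. Also $\|\beta_{J^c}\|_0=s'$, $\|\beta\|_\infty\le2$ and $M^{-1}I\preceq\Sigma\preceq MI$.*

*(iii) $\mathbb E|\xi(w)|\ge d(1-d/N)$ and $\mathbb E\,\#\{j:w_j=1\}\ge d(1-d/N)/2$.*

*(iv) If the data follow (1.1) given the triple, every set $O\subset J$ computed from the data in polynomial time satisfies*

$$\frac{\mathbb E|O\cap\xi(w)|}{d}\le\frac{\mathbb E|O|}{N}+o(1).$$

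*Proof.* Let $m$ be the largest power of two not exceeding $\min(d,\sqrt N/\log p)$, and put $\ell=d/m$. Let $\mathsf H$ be the $N\times N$ block-diagonal matrix whose blocks are Sylvester–Hadamard matrices of order $\ell$. Then $\mathsf H/\sqrt\ell$ is orthogonal. Each column of a block has entries $\pm1$, at least half of which are $+1$.

For a small constant $c_0=c_0(M)\le0.01$, put

$$\mu_0^2=c_0\min\Big(\frac1{\log^3p},\ \frac n{sm}\Big),\qquad\mu_1=\frac{\delta\sqrt{\log p}}{10},\qquad\alpha=\mu_0\sqrt{\frac{s'}{4n\ell}}.$$

Let $w=\mathsf H\mathbf 1_D$, where $D\subset J$ is uniformly random of size $m$. Define $(\beta,\Sigma)$ by (A.5), with $U$ uniformly random and

$$a=\alpha w,\qquad\nu=\mu_1\sqrt{\frac{s'}{4n}},\qquad t=\nu'\alpha,\qquad\gamma=t\gamma_0\mathbf 1.$$

Since $\nu^2\asymp\rho$, we have $t^2\asymp\rho\mu_0^2sm/(nd)$, which gives (i). Since $\|w\|^2=m\ell=d$, we have $\|a\|^2\le c_0$, and Lemma A.1 gives (ii). A given element of $D$ is alone in its block with probability at least $1-d/N$. On such a block, $w$ is a Hadamard column. This gives (iii).

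Suppose that (iv) fails by a constant $\epsilon>0$ along a subsequence. We construct a test for BPC with $N'=\lceil p^{1-\delta/2}\rceil$ columns and a planted $m\times s'$ submatrix. These parameters satisfy the conditions of the hypothesis by C2 and C3. Consider first the alternative, and condition on the planted rows $D_0$ and columns $U_0$.

*Step 1: Gaussian copies.* Let $L=\lceil\log^2p\rceil$. Apply Lemma A.3 with $\theta=\mu_0\mathbf 1\in\mathbb R^L$ and $\pi=1/2$. Replace each bit by a draw from $f_\theta$ if it is one, and from $f^\dagger$ if it is zero. Up to total variation $p^{-2}$, this produces $L$ independent matrices, each equal to $\mu_0\mathbf 1_{D_0}\mathbf 1_{U_0}^T$ plus standard Gaussian noise. Steps 2–4 are applied independently to each of them.

*Step 2: spreading the rows.* Permute the rows uniformly at random, and let $D$ be the image of $D_0$. Multiply on the left by $\mathsf H/\sqrt\ell$. The mean becomes $\mu_0\ell^{-1/2}w\mathbf 1_{U_0}^T$, and the noise remains standard.

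*Step 3: adding one stronger row.* Append standard Gaussian columns until there are $p'=p-N$ columns. Put $\pi=4N'/p$ and draw $N_1\sim\mathrm{Bin}(p'-s',\pi)$. Except with probability $e^{-cN'}$, we have $N_1+s'\ge N'$. Mark all the $N'$ original columns and $N_1+s'-N'$ of the new ones.

Now add a row, using Lemma A.3 with $\theta=\mu_1$ and this $\pi$. Its entries are drawn from $f_{\mu_1}$ in marked columns and from $f^\dagger$ elsewhere. The lemma applies because $\log(1/\pi)\ge(\delta/3)\log p$. Finally, permute the columns uniformly at random, and let $U$ be the image of $U_0$.

Every planted column is marked. Exactly $N_1$ of the other $p'-s'$ columns are marked, so after the permutation their marks are independent Bernoulli$(\pi)$ variables. The marks are also independent of the first $N$ entries of those columns. Up to total variation $O(p^{-3})$, the resulting $(N+1)\times p'$ matrix is therefore

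$$A=\begin{pmatrix}\mu_0\ell^{-1/2}w\\ \mu_1\end{pmatrix}\mathbf 1_U^T+\text{standard Gaussian noise}.$$

*Step 4: regression data.* Draw standard Gaussian matrices $F=[X_J,\mathbf e]$ of size $n\times(N+1)$ and $Z'$ of size $n\times p'$. As $N\le n/2$, we have $\|F\|_{\rm op}\le2\sqrt n$ except with probability $e^{-cn}$. On that event, put

$$X_{J^c}=\frac{FA}{2\sqrt n}+\Big(I-\frac{FF^T}{4n}\Big)^{1/2}Z',\qquad y=X_J\gamma+\sqrt{1+\nu^2}\,\mathbf e.$$

Given $(F,w,U)$, the matrix $X_{J^c}$ equals $(X_Ja+\nu\mathbf e)u^T$ plus standard Gaussian noise. So $(X,y)$ follows (A.5). None of the steps uses $D_0$ or $U_0$. The total variation errors over all $L$ copies sum to $o(1)$, so we may treat the copies as exact.

*Step 5: recovering the planted rows.* Compute $O$ from each copy. The score of an original row is the fraction of its block, after the permutation, that lies in $O$. The scores of all rows sum to $|O|$. The scores of the planted rows sum to at least $|O\cap\xi(w)|/\ell$, because $w$ vanishes on blocks without a planted row.

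The law of the data depends on the row permutation only through $D$. Hence all planted rows have the same expected score, and so do all other rows. The expected score of a planted row is at least

$$\mathbb E|O\cap\xi(w)|/d\ge\mathbb E|O|/N+\epsilon.$$

The average expected score is $\mathbb E|O|/N$, so that of any other row is at most $\mathbb E|O|/N$.

Average the scores over the $L$ copies. By Hoeffding's inequality, the $m$ rows with the largest averages are exactly $D_0$, except with probability at most $Ne^{-L\epsilon^2/2}\to0$. Reject the null if these rows share at least $s'$ all-one columns in the original matrix.

Under the alternative, this test rejects with probability tending to one. Under the null, an all-one $m\times s'$ submatrix exists with probability at most $p^{m+s'}2^{-ms'}$. This tends to zero because $m,s'\ge3\log_2p$. The test runs in polynomial time, which contradicts BPC. ∎

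**Proof of Theorem 2.3.** By (F2), we may assume $q\le10^{-5}$ and ignore the leading term $1$. Let $N$ be the largest power of two not exceeding $s/2$. Let $d$ be the smallest power of two that is at least $\max(20qs,3\log_2p)$. Then $d\le N/100$. Apply Lemma A.4 with $\gamma_0=1$ and $O=J\setminus\widehat\xi$. The random parameter lies in $\Theta$.

Suppose that $R(\widehat\beta)\le Nt^2/100$ along a subsequence. Outside $\xi(w)$, the entries of $\beta_J$ equal $t$. Hence

$$\mathbb E|O|\le d+N/100\le N/50.$$

Every $j$ with $w_j=1$ has $\beta_j=0$. By (iii) and (A.4),

$$\mathbb E|O\cap\xi(w)|\ge0.49d-2qs\ge0.39d.$$

These two bounds contradict (iv). Therefore, by (i),

$$R(\widehat\beta)>\frac{Nt^2}{100}\ge c\rho\min\Big(\frac sd,\ \frac{s^{5/2}}{dn\log^4p},\ \frac{s^2}{n\log^4p}\Big).$$

If $d\le40qs$, this gives the claim. Otherwise $d\le6\log_2p$, the third term is the smallest, and the claim follows again. ∎

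**Proof of Corollary 2.2.** For the upper bound, take $q=\min(1,s^{3/2}\sqrt{\log p}/n)$ in Theorem 2.4. For the lower bound, take $q=c'\min\{1,s^{3/2}/(n\log^4p)\}$ in Theorem 2.3. Since $s^2/(n\log^4p)\to\infty$, every polynomial-time member of $\mathcal D(q)$ has risk at least $c\rho/c'$. This exceeds $c_1\rho$ when $c'$ is small. ∎

**Proof of Theorem 3.2.** Let $N$ be the largest power of two not exceeding $n/2$. Let $d$ be the smallest power of two that is at least $\max(2k,3\log_2p)$. Then $d\prec s\prec N$. Apply Lemma A.4 with $\gamma_0=0$ and $O=\widehat\xi\cap J$. The random parameter lies in $\Theta$, because $d+s'\le s$.

Since $s\ge\sqrt n\log^4p$, property (i) gives

$$\frac{nt^2}{\log p}\ge c\min\Big(\frac sd,\ \log^4p\Big)\to\infty.$$

Thus every subset of $\xi(w)$ of size $k$ is admissible in the definition of power. By (ii) and (iii), $|\xi(w)|/d\to1$ in probability. Averaging over these subsets gives

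$$\mathbb E|O\cap\xi(w)|/d\ge\mathrm{Pow}_{k,\tau}-o(1).$$

On the other hand, $\mathrm{FDP}\ge(|O|-s)_+/(|O|\vee1)\ge(|O|-s)/N$. Hence $\mathbb E|O|/N\le q+s/N=q+o(1)$. Property (iv) now gives $\mathrm{Pow}_{k,\tau}\le q+o(1)$. ∎
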